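# Kernels with Fewer Vertices: Feedback Vertex Set Below Quadratic, and Linear Approximate Kernels for Hitting Set

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that Feedback Vertex Set has a deterministic kernel with $\tilde O(k^{5/3})$ vertices. The best previous bound was quadratic, first obtained by Thomassé in 2009. We also give a randomized $(1+\varepsilon)$-approximate kernel for $d$-Hitting Set with $O(k\varepsilon^{-2}\log d)$ elements, answering a question of Fomin, Le, Lokshtanov, Saurabh, Thomassé and Zehavi. Two further results are a deterministic exact kernel for $d$-Hitting Set with $\tilde O(k^{1+1/d})$ elements and a randomized exact kernel for $d$-Set Packing with $O(k\log^3k)$ elements.

## 1. Introduction

Abu-Khzam, Bazgan, Chopin and Fernau [2] showed that kernelization-style reduction rules can preserve approximation guarantees, and applied this to the duals of domination problems. Lokshtanov et al. [17] later developed a general theory of approximate kernels. The underlying question is how few vertices a polynomial-time reduction can leave while preserving the optimum, exactly or approximately. We study it for three basic problems.

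- **Feedback Vertex Set (FVS).** Can an undirected graph be made acyclic by deleting at most $k$ vertices?
- **$d$-Hitting Set.** Given a family of sets of size at most $d$, can $k$ elements meet them all? Domination problems are hitting set problems on neighbourhoods.
- **$d$-Set Packing.** Does such a family contain $k$ disjoint sets?

A *kernel* is a polynomial-time reduction to an equivalent instance of the same problem, whose size and parameter are bounded by a function of $k$. Throughout, $d$ and $\varepsilon$ are fixed, and $\tilde O$ hides polylogarithmic factors.

### Previous results

**FVS.** Thomassé [22] gave a kernel with $4k^2$ vertices. Iwata [15] improved this to $2k^2+k$ vertices and $4k^2$ edges. There is no kernel with $O(k^{2-\delta})$ *edges* unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$ [8]. To our knowledge, no subquadratic bound on the number of *vertices* was known.

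**Exact hitting and packing.** Abu-Khzam [1] gave kernels with $O(k^{d-1})$ elements for both set problems. For packing, this is still the bound quoted in December 2026 [16]. For hitting, Sheng and Xiao [20] recently obtained $O(k\log^3k)$ elements with randomization, and $O(k^{7/4}\log^{3/2}k)$ deterministically.

**Approximate hitting.** Fomin et al. [9] obtained $O(k)$ elements with approximation ratio $d-\frac{d-1}{d}$. Their second open problem asks whether ratio $1+\varepsilon$ is possible with $O(f(\varepsilon)k)$ elements.

### New results

**Theorem 1.** FVS has a deterministic kernel whose output is a simple graph with $\tilde O(k^{5/3})$ vertices.

**Theorem 2.** For all $d\ge2$ and $0<\varepsilon\le1$, $d$-Hitting Set has a randomized $(1+\varepsilon)$-approximate kernel with $O(k\varepsilon^{-2}\log d)$ elements. It also has one with $O_{d,\varepsilon}(k)$ elements that increases neither $k$ nor the number of sets. Both fail with probability at most $4^{-\min(\tau,k+1)}$, where $\tau$ is the minimum size of a hitting set.

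**Theorem 3.** For every $d\ge3$, $d$-Hitting Set has a deterministic kernel with $\tilde O(k^{1+1/d})$ elements.

**Theorem 4.** For every $d\ge3$, $d$-Set Packing has a randomized kernel with $O_d(k\log^3k)$ elements. No-instances always map to no-instances. Yes-instances map to yes-instances with probability at least $3/4$.

The exact kernels re-encode the input. As in [20], they may increase the parameter and the number of edges or sets. We do not settle whether any of the three problems has an exact kernel with $O(k)$ vertices or elements.

Passing through a formula with few variables and many clauses is the approach of Sheng and Xiao [20]. They use clauses of width $d\ge3$, which cost no elements in $d$-Hitting Set. FVS presents two further difficulties: cycles have unbounded length, and the standard encoding makes only clauses of width two free. We overcome these by verifying a solution while reading only a small part of the quadratic kernel. Clauses of width two certify that the unread part is harmless.

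## 2. Two encoding tools

We may assume that $k$ exceeds any fixed constant, since otherwise brute force takes polynomial time.

### 2.1 Systems

A *checker* is a fixed deterministic random-access algorithm that runs in time $\tilde O(N)$ on $N$-bit inputs. An *$r$-system of size $N$* consists of:

- a fixed bit string $w$, the *advice*;
- Boolean variables $z$, with $|w|+|z|\le N$;
- a CNF formula $\Psi(z)$ with clauses of width at most $r$;
- a checker.

The system is *satisfiable* if some $z$ satisfies $\Psi$ and the checker accepts $(w,z)$. The clauses of $\Psi$ do not count towards the size.

We use the quasilinear Cook–Levin theorem [7, 14, 19] in the following form. For a checker and an input length $N$, one can construct in polynomial time a 3-CNF formula with $\tilde O(N)$ variables and clauses, including $N$ input variables. An assignment to the input variables extends to a satisfying assignment exactly when the checker accepts it.

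**Lemma 5.** In polynomial time one can convert:

(a) a 2-system of size $N$ into an equivalent FVS instance on a simple graph with $\tilde O(N)$ vertices;

(b) a $d$-system of size $N$, for $d\ge3$, into an equivalent $d$-Hitting Set instance with $\tilde O(N)$ elements.

*Proof.* Let $\Phi$ be the Cook–Levin formula, with the advice fixed by unit clauses. The system is satisfiable exactly when $\Phi\wedge\Psi$ is.

For (b), take the literals as elements. The sets are the clauses and all pairs $\{v,\neg v\}$. The budget is the number of variables. Solutions are then exactly the satisfying assignments.

For (a), discard tautologies and move the distinct unit clauses of $\Psi$ into $\Phi$. Build a graph $J$ as follows.

- Each variable $v$ gives two adjacent literal vertices $v$ and $\neg v$.
- Each clause of $\Phi$ gives a clique with one new vertex for each of its literals $\ell$. That vertex is joined to the literal vertex $\neg\ell$.
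- Each clause $\ell\vee\ell'$ of $\Psi$ gives an edge between the literal vertices $\neg\ell$ and $\neg\ell'$.

The graph $J$ has $\tilde O(N)$ vertices. Let $t$ be the number of variables plus the number of clauses of $\Phi$. An independent set of size $t$ must choose one literal for each variable and one true literal in each clause of $\Phi$, without falsifying a clause of $\Psi$. So the independence number $\alpha(J)$ is at least $t$ exactly when $\Phi\wedge\Psi$ is satisfiable.

Form $H$ by replacing every vertex of $J$ with two adjacent copies, and every edge with all four edges between the copies. We claim that the largest induced forest in $H$ has $2\alpha(J)$ vertices.

The copies of an independent set induce a matching, which gives the lower bound. Conversely, take an induced forest, and let $V_i$ be the set of vertices of $J$ with exactly $i$ copies in it. The forest has no triangle, so no vertex of $V_2$ has a neighbour in $V_1\cup V_2$. Also $J[V_1]$ is a forest, hence bipartite. Therefore $\alpha(J)\ge|V_2|+|V_1|/2$, which proves the claim.

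Output $H$ with budget $|V(H)|-2t$. ∎

### 2.2 Reading a table through clauses of width two

We use the explicit dispersers of Ta-Shma, Umans and Zuckerman [21], in the following weak form. For powers of two $s\le m$, one can construct in time $\mathrm{poly}(m)$ a bipartite graph with left side $[m]$ and right side $W_s$ such that:

- all left degrees are at most $\Lambda$, and $|W_s|\ge s/\Lambda$;
- every $s$ left vertices together have at least $|W_s|/2$ neighbours.

Here $\Lambda=(\log 2m)^{O(1)}$ is an integer independent of $s$. These conditions imply $|W_s|\le2s\Lambda$.

**Lemma 6.** Let a table have $m$ rows of $\ell$ bits, and let $q\le m$. In polynomial time one can construct clauses of width two on $\tilde O(m+q\ell)$ new variables, with $\tilde O(m)$ bits of advice, that have the following property. A checker given a list $Q$ of at most $q$ row numbers can attempt to read those rows, and:

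1. whenever the clauses hold, it either rejects or obtains the correct rows;
2. for every $Q$, there is an assignment satisfying the clauses on which it does not reject.

*Proof.* Round $m$ up to a power of two. Take the dispersers for all powers of two $s\le q$, with a common left side and disjoint right sides. Replace each right vertex with $4\Lambda$ copies, called *slots*. There are $q\cdot\mathrm{polylog}(m)$ slots and $\tilde O(m)$ edges. This graph is the advice.

Consider $j$ rows, where $1\le j\le q$, and choose $s$ with $s\le j<2s$. These rows have at least $4\Lambda\cdot s/(2\Lambda)=2s>j$ neighbouring slots. By Hall's theorem, any set of at most $q$ rows can be matched to distinct slots.

Give each slot $v$ variables $y_{v,1},\dots,y_{v,\ell}$. Give each edge between a row $i$ and a slot $v$ a variable $a_{i,v}$. For every $j\le\ell$, add the width-two clause
$$a_{i,v}\ \Longrightarrow\ (y_{v,j}=\text{bit $j$ of row $i$}).$$

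For each $i\in Q$, the checker finds a slot $v$ with $a_{i,v}=1$ and reads it. It rejects if there is none. The clauses give property 1. For property 2, set $a_{i,v}=1$ exactly on a matching of $Q$, and fill the matched slots accordingly. ∎

## 3. Feedback Vertex Set: proof of Theorem 1

Put $b=\lceil k^{1/3}\rceil$. We construct an equivalent 2-system of size $\tilde O(k^2/b+kb^2)$.

### 3.1 Preparation

Apply Iwata's kernel [15] to obtain a multigraph $G$ with $O(k^2)$ vertices and edges. If the budget decreased, add disjoint triangles to restore it to $k$. Run a 2-approximation algorithm for FVS [4]. Either we can answer no, or we have a feedback vertex set $X$ with $|X|\le2k$.

Subdivide every edge three times. This preserves the optimum and the bound $O(k^2)$. Now $G$ is simple, $X$ is independent, and $G-X$ is a forest.

A *port* is a vertex with a neighbour in $X$. Each port $p$ has exactly two neighbours: a vertex $x(p)\in X$ and a non-port outside $X$. Call $p\,x(p)$ its *port edge*. Every edge of $G$ is either a port edge or an edge of $G-X$.

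Join a new root $\rho$ to one non-port in every component of $G-X$. This gives a rooted tree $T$ in which all ports are leaves. The root is auxiliary and will always be treated as deleted.

The next lemma is a standard tree partition in the style of Frederickson [11].

**Lemma 7.** In polynomial time one can find a set $R\subseteq V(T)$ and a partition of $E(T)$ into subtrees, called *clusters*, such that:

1. $R$ contains $\rho$ and no port;
2. $|R|$ and the number of clusters are $O(k^2/b)$;
3. every cluster has at most $2b$ edges and at most two vertices of $R$;
4. every component of $T-R$, together with all its incident edges in $T$, lies in one cluster.

*Proof.* While the remaining tree has a vertex whose subtree has more than $b$ vertices, mark a deepest such vertex and remove its subtree. At most $|V(T)|/b$ vertices are marked, and none is a leaf of $T$. Let $R$ be the closure of $\rho$ and the marked vertices under lowest common ancestors. The closure at most doubles the size and adds no leaf.

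Every component of $T-R$ has at most $b$ vertices. It has one edge up to $R$ and at most one edge down to $R$. Indeed, two edges down would put a lowest common ancestor of two vertices of $R$ inside the component.

A *piece* is either such a component with its incident edges, or an edge with both ends in $R$. Fewer than $|R|$ pieces have two vertices of $R$, since each of them contains the parent edge of its lower $R$-vertex. Make each of these pieces a cluster.

Every other piece has one vertex of $R$ and at most $b$ edges. At each vertex of $R$, group these pieces greedily into clusters with between $b$ and $2b$ edges, leaving at most one smaller cluster. ∎

Call the components of $T-R$ *cells*. By property 4, every vertex of $T-R$ belongs to exactly one cluster.

For a cluster $C$ and a nonempty set $Z\subseteq V(C)\cap R$, let $C_Z$ be the component of $C-(R\setminus Z)$ that contains $Z$. This is well defined, because either $|Z|=1$ or nothing is removed from $C$.

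For each $x\in X$, partition the ports adjacent to $x$ into *bundles* of size $b$, with at most one smaller bundle. There are $O(k^2/b)$ bundles. Write $B(p)$ for the bundle of a port $p$, and $x(B)$ for the vertex of $X$ that owns a bundle $B$.

**The table.** There is one row for each cluster $C$. It lists the vertices and edges of $C$, and every bundle containing a port of $C$. For each port $p$ of each such bundle, it records $p$, $x(p)$, and the numbers of the bundle, cell and cluster of $p$. A row has $O(b^2\log k)$ bits. Apply Lemma 6 with $q=3k$, adding empty rows if necessary.

Name the vertices by positive integers. The *code* $\langle p\rangle$ of a port is the pair $(p,x(p))$, written in a fixed number $\lambda=O(\log k)$ of bits.

### 3.2 The system

The advice contains $k$, $X$, $R$, all sets $V(C)\cap R$, all owners $x(B)$, and the advice of Lemma 6. In addition to the variables of Lemma 6, the variables encode:

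- a set $S$ of at most $k$ vertices of $G$;
- a list $Q$ of at most $3k$ clusters, called *open* (the others are *closed*);
- a $\lambda$-bit *tag* $\pi_C$ for every cluster $C$;
- the bits $t_x$, $u_B$ and $g_{C,Z,i,\beta}$ specified in (V2) below.

Put $S^+=S\cup\{\rho\}$ and $Z(C)=(V(C)\cap R)\setminus S^+$. A port $p$ is *live* if $x(p)\notin S$. A bundle is *fetched* if it contains a port of an open cluster.

The *skeleton* $K$ is a multigraph. Its vertices are those of $X$, $R$ and the open clusters, except those in $S^+$. Its edges are:

1. the edges of open clusters and the port edges of their ports, provided both ends lie outside $S^+$;
2. for each closed cluster with $|Z(C)|=2$, an edge joining the two vertices of $Z(C)$;
3. for each closed cluster with $Z(C)\ne\emptyset$ whose tag has second field $x\in X\setminus S$, an edge from $x$ to the first vertex of $Z(C)$.

The checker reads the rows in $Q$ and verifies the following conditions.

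**(V1)** Every vertex of $S\setminus(X\cup R)$ lies in an open cluster.

**(V2)** The auxiliary bits have these values:

- For $x\in X$: $t_x=1$ exactly when $x\notin S$.
- For a bundle $B$: $u_B=1$ exactly when $x(B)\notin S$ and $B$ is not fetched.
- For a cluster $C$, a nonempty $Z\subseteq V(C)\cap R$, $i\le\lambda$ and $\beta\in\{0,1\}$: $g_{C,Z,i,\beta}=1$ exactly when $C$ is closed, $Z=Z(C)$, and bit $i$ of $\pi_C$ is $\beta$.

**(V3)** If two distinct live ports from fetched bundles lie in the same cell, then their cluster is open.

**(V4)** The skeleton $K$ is acyclic, where parallel edges count as a cycle.

These tests use only the advice, the variables and the rows that were read. Sorting and graph search perform them in quasilinear time.

Finally, we add two families of clauses to those of Lemma 6.

**(A)** For every $C$ and $Z$, every port $p$ of $C_Z$, and every $i\le\lambda$:
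$$\neg t_{x(p)}\ \vee\ \neg g_{C,Z,i,\,1-\langle p\rangle_i}.$$

**(B)** For every ordered pair of distinct ports $p,p'$ in the same cell:
$$\neg u_{B(p)}\ \vee\ \neg t_{x(p')}.$$

The system can be built in polynomial time. Reading the table costs $\tilde O(k^2/b+kb^2)$ bits, and everything else costs $\tilde O(k^2/b)$ bits. The size is therefore $\tilde O(k^{5/3})$.

### 3.3 Correctness

Given $S$, call a cluster $C$ *quiet* if it contains no vertex of $S\setminus R$ and every component of $C-S^+$ contains at most one live port. The *correct tag* of a quiet cluster is $\langle p\rangle$ if $Z(C)\neq\emptyset$ and $C_{Z(C)}$ contains a live port $p$. Otherwise it is the zero string.

**Lemma 8.** If every closed cluster is quiet and has its correct tag, then $K$ is acyclic if and only if $G-S$ is acyclic.

*Proof.* We transform $G-S$ into $K$, one closed cluster $C$ at a time. A vertex of $C$ outside $R$ is incident only with edges of $C$ and possibly its own port edge.

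A component of $C-S^+$ that has no vertex of $R$ is therefore a tree joined to the rest of the graph by at most one edge. Deleting it does not affect acyclicity.

If $Z(C)=\emptyset$, nothing of $C$ remains. Otherwise the only remaining component is $C_{Z(C)}$. If it has a live port $p$, add the port edge of $p$ to it. The result is a tree that can meet the rest of the graph only in $Z(C)$ and, if $p$ exists, in $x(p)$. The skeleton edges of types 2 and 3 for $C$ form a tree on exactly these vertices.

Replace the first tree with the second. Contracting either tree to a point gives the same multigraph. Contracting a subtree, while keeping all other edges as loops or parallel edges where necessary, preserves both the presence and the absence of cycles. So the replacement does not affect acyclicity. ∎

**Lemma 9.** If the system is satisfiable, then $G$ has a feedback vertex set of size at most $k$.

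*Proof.* Take a satisfying assignment and a closed cluster $C$. By (V1), $C$ contains no vertex of $S\setminus R$. Thus the components of $C-S^+$ are cells, together with $C_{Z(C)}$ if $Z(C)\ne\emptyset$.

Suppose a cell of $C$ has distinct live ports $p,p'$. Then $t_{x(p)}=t_{x(p')}=1$, so clauses (B) force $u_{B(p)}=u_{B(p')}=0$. By (V2), both bundles are fetched. By (V3), $C$ is open, a contradiction.

Suppose next that $Z(C)\ne\emptyset$ and $p$ is a live port of $C_{Z(C)}$. Clauses (A) and condition (V2) force $\pi_C=\langle p\rangle$. Hence there is at most one such port, and $C$ is quiet.

The tag of $C$ can be incorrect only when the correct tag is zero. Correcting such tags can only remove edges from $K$. By (V4) and Lemma 8, $G-S$ is acyclic. ∎

**Lemma 10.** If $G$ has a feedback vertex set $S$ of size at most $k$, then the system is satisfiable.

*Proof.* We first show that at most $3k$ clusters are not quiet. At most $k$ clusters contain a vertex of $S\setminus R$.

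In every other non-quiet cluster $C$, some component of $C-S^+$ has two live ports $p,p'$. The path between them and their two port edges form a path from $x(p)$ to $x(p')$ in $G-S$. Its ends are distinct because $G-S$ is acyclic. Choose one such path for each of these clusters. The chosen paths are edge-disjoint.

Represent each path by an edge between its ends. The resulting multigraph on $X$ is a forest. Otherwise, the paths corresponding to a cycle would form a nonempty subgraph of $G-S$ with all degrees even, and such a subgraph contains a cycle. So there are at most $|X|\le2k$ paths.

Let $Q$ list the non-quiet clusters, and give every closed cluster its correct tag. Set the auxiliary bits according to (V2), and the table variables according to Lemma 6.

Condition (V1) holds by definition. Each cell of a quiet cluster lies inside one component of $C-S^+$, so every cell with two live ports belongs to an open cluster. This proves (V3). It also proves clauses (B): if $p$ and $p'$ are both live then $B(p)$ is fetched, and otherwise $u_{B(p)}=0$ or $t_{x(p')}=0$. Clauses (A) hold because the tags are correct. Finally, (V4) follows from Lemma 8. ∎

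Lemmas 9 and 10 show that the system is equivalent to the input. Lemma 5(a) converts it into an FVS instance with $\tilde O(k^{5/3})$ vertices. This proves Theorem 1. ∎

## 4. Linear approximate kernels: proof of Theorem 2

We use the definitions of [17]. In an instance $(\mathcal F,k)$, a hitting set $S$ has value $\min(|S|,k+1)$. An *$\alpha$-approximate kernel* consists of two polynomial-time algorithms. The first outputs an instance whose size and parameter are bounded in terms of $k$. The second lifts every $c$-approximate solution of that instance to an $\alpha c$-approximate solution of the input, for every $c\ge1$. In our randomized version, success means that this holds for all solutions simultaneously.

The construction represents a solution by a Bloom filter [5]. Linearly many positions suffice because we only need to control the at most $d^s$ sets of each size $s$ produced by the usual branching algorithm.

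Let $U$ be the universe. Assume that $\mathcal F$ is nonempty and does not contain the empty set. For an integer $D\ge1$, chosen below, put
$$\eta=\frac{\varepsilon}{1+\varepsilon},\qquad m=\left\lceil\frac{ek}{\eta}\,(5d)^{1/(\eta D)}\right\rceil,\qquad \tau_k=\min(\tau,k+1).$$

**Reduction.** Choose independent uniformly random maps $h_1,\dots,h_D:U\to[m]$. For $a\in U$ and $A\subseteq U$, define
$$\Gamma(a)=\{(j,h_j(a)):j\in[D]\},\qquad \Gamma(A)=\bigcup_{a\in A}\Gamma(a).$$

The new universe is $[D]\times[m]$. For each $E\in\mathcal F$, the new family $\mathcal F'$ contains every set obtained by choosing one member of $\Gamma(a)$ for each $a\in E$. This gives at most $D^d$ sets for each $E$, all of size at most $d$. Remove duplicates and put $k'=D(k+1)-1$.

For $Y\subseteq[D]\times[m]$, let $W(Y)=\{a\in U:\Gamma(a)\subseteq Y\}$. Then
$$Y\text{ hits }\mathcal F'\iff W(Y)\text{ hits }\mathcal F. \tag{1}$$
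Indeed, some set generated by $E$ avoids $Y$ exactly when each $\Gamma(a)$, $a\in E$, has a member outside $Y$.

If $S$ hits $\mathcal F$, then $\Gamma(S)$ hits $\mathcal F'$. The optimum value of the new instance therefore satisfies
$$\mathrm{OPT}'\le D\tau_k. \tag{2}$$

**The good event.** Fix orders on $U$ and $\mathcal F$, and define a branching tree with root $\emptyset$. A node $A$ is a leaf if it hits $\mathcal F$ or has size $k+1$. Otherwise its children are the sets $A\cup\{a\}$, where $a$ ranges over the first member of $\mathcal F$ disjoint from $A$.

This tree is used only in the analysis, and it does not depend on the random maps. It has at most $d^s$ leaves of size $s$, and every leaf has size at least $\tau_k$.

Fix a leaf $A$ of size $s$. Reveal its $Ds$ hash values one at a time. Each repeats an earlier value of the same map with conditional probability at most $k/m$. The number of repeats is $Ds-|\Gamma(A)|$. With $t=\lceil\eta Ds\rceil$, the probability of at least $t$ repeats is at most
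$$\binom{Ds}{t}\Big(\frac km\Big)^t\le\Big(\frac{ek}{\eta m}\Big)^t\le(5d)^{-s}.$$

Take a union bound over the leaves. Except with probability at most $\sum_{s\ge\tau_k}5^{-s}\le4^{-\tau_k}$,
$$|\Gamma(A)|\ge(1-\eta)D|A|\quad\text{for every leaf }A. \tag{3}$$

**Lifting.** Let $Y$ hit $\mathcal F'$, and start with $S=\emptyset$. While $S$ does not hit $\mathcal F$, take the first set it misses and add to $S$ the first element of that set in $W(Y)$. Such an element exists by (1).

The final set $S$ hits $\mathcal F$. Its first $\min(|S|,k+1)$ chosen elements form a leaf $A$, and $\Gamma(A)\subseteq Y$. By (3) and $k'+1=D(k+1)$,
$$\min(|Y|,k'+1)\ge(1-\eta)D\min(|S|,k+1).$$
Combining this with (2) and $(1-\eta)^{-1}=1+\varepsilon$ gives the required guarantee:
$$\frac{\min(|S|,k+1)}{\tau_k}\le(1+\varepsilon)\,\frac{\min(|Y|,k'+1)}{\mathrm{OPT}'}.$$

For $D=\lceil\eta^{-1}\log_2(5d)\rceil$, we have $m=O(k/\varepsilon)$, so there are $Dm=O(k\varepsilon^{-2}\log d)$ elements. For $D=1$, the reduction simply merges elements at random. Then $k'=k$, the number of sets does not grow, and there are $O(\varepsilon^{-1}(5d)^{1+1/\varepsilon}k)$ elements. ∎

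## 5. Deterministic exact hitting: proof of Theorem 3

Like [20], we use tables of polynomial evaluations. The new ingredients are a short certificate that the evaluation points are good, and a way to divide the description of a point among the $d$ literals of a clause.

Apply the kernel of [1] and dispose of trivial instances. We may then identify the universe $U$ with a subset of $\{0,1\}^\lambda$, where $\lambda=O(\log k)$.

For a nonempty $S\subseteq\{0,1\}^\lambda$ with $|S|\le k$, let $P(S)$ be the set of all prefixes of its members, including the empty word. The *fringe* of $S$ consists of the words of length at most $\lambda$ that lie outside $P(S)$ and extend a word of $P(S)$ by one bit. Then $|P(S)|\le k(\lambda+1)$, and the fringe has at most $k\lambda$ words. Every word of $\{0,1\}^\lambda\setminus S$ has a prefix in the fringe.

Choose a prime $q$ between $2dk\lambda(\lambda+1)$ and twice that number. To a word $v$ of length $n\le\lambda$ associate the polynomial
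$$f_v(\xi)=\xi^n+\sum_{i=1}^n v_i\xi^{i-1}\in\mathbb F_q[\xi].$$
Distinct words give distinct polynomials, which agree on at most $\lambda$ points.

Put $M(\sigma)=\{f_v(\sigma):v\in P(S)\}$. A point $\sigma\in\mathbb F_q$ is *bad* for a fringe word $v$ if $f_v(\sigma)\in M(\sigma)$. At most a $1/(2d)$ fraction of the points are bad for any given fringe word.

Let $L=\lceil2d^2\ln(2k\lambda)\rceil$ and choose $L$ independent random points. By Hoeffding's inequality, the probability that at least $L/d$ of them are bad for a given fringe word is at most $e^{-L/(2d^2)}\le1/(2k\lambda)$. Hence there exist $\sigma_1,\dots,\sigma_L$ such that
$$\text{for each fringe word, $\sigma_j$ is bad for fewer than $L/d$ indices $j$.} \tag{4}$$

**The system.** Write each $\sigma\in\mathbb F_q$ as $d$ digits $\sigma[1],\dots,\sigma[d]$ in base $\lceil q^{1/d}\rceil$. The variables encode a nonempty set $S$ of words within the budget, and points $\sigma_1,\dots,\sigma_L$. There is also a bit $z_{j,i,\gamma,c}$ for every $j\le L$, $i\le d$, digit $\gamma$, and $c\in\mathbb F_q$.

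The checker verifies (4), and verifies that
$$z_{j,i,\gamma,c}=1\iff \sigma_j[i]=\gamma\ \text{ and }\ c\notin M(\sigma_j).$$
The size of the system and the running time of the checker are both $\tilde O(k^{1+1/d})$.

Write each input set as $\{a_1,\dots,a_d\}$, repeating elements if necessary. For every choice of prefixes $v_i$ of $a_i$, every $j\le L$, and every $\sigma\in\mathbb F_q$, add the clause
$$\bigvee_{i=1}^d\neg z_{j,\,i,\,\sigma[i],\,f_{v_i}(\sigma)}. \tag{5}$$
There are polynomially many clauses.

**Correctness.** Suppose $S$ is a hitting set within the budget. Choose points satisfying (4) and set the bits as specified. If $\sigma\ne\sigma_j$, some digit differs, so (5) holds. If $\sigma=\sigma_j$, choose $i$ with $a_i\in S$. Then $f_{v_i}(\sigma)\in M(\sigma_j)$, so (5) holds again.

Conversely, suppose the checker accepts but $S$ misses an input set. Choose a fringe prefix $v_i$ of each $a_i$ in that set. By (4), some $\sigma_j$ is bad for none of these $d$ words. The clause (5) for this $j$ and $\sigma=\sigma_j$ is then false. So in every satisfying assignment, $S\cap U$ is a hitting set.

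Lemma 5(b) completes the proof. ∎

## 6. Exact packing: proof of Theorem 4

We combine colour coding [3] with two-level perfect hashing [12], which was used for hitting sets in [20]. The hash functions are selected by a version of the classical wheel gadget for 3-dimensional matching [13].

Pad every input set with private elements so that it has size exactly $d$. Let $U$ be the resulting universe, and put
$$n=dk,\qquad r=\lceil\log_2(8n)\rceil,\qquad m=r^2.$$
Choose independent uniformly random maps $h:U\to[n]$ and $g_1,\dots,g_r:U\to\mathbb Z_m$. Call $A\subseteq U$ *separated* if, for every bucket $\beta\in[n]$, some $g_a$ is injective on $A\cap h^{-1}(\beta)$.

A fixed $n$-element set is separated with probability at least $3/4$. Indeed, a given bucket receives more than $r$ of its elements with probability at most $1/(r+1)!\le2^{-r}$. If it receives at most $r$, each $g_a$ fails with probability at most $\binom r2/m<1/2$. The total failure probability is therefore at most $2n\cdot2^{-r}\le1/4$.

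**Construction.** For every $\beta\in[n]$ and $a\in[r]$, create a *wheel*. For each $i\in\mathbb Z_m$, this wheel has a *slot* $s_{\beta,a,i}$, elements $p_{\beta,a,i}$ and $o_{\beta,a,i}$, and a block $Q_{\beta,a,i}$ of $d-2$ elements. For each $\beta$, identify the $r$ elements $o_{\beta,a,0}$ into a single *token*. Call the slots and the non-token $o$-elements *loose*.

The output family has three kinds of sets, all of size $d$.

1. **Wheel sets.** Each position has a *closing set* $Q_{\beta,a,i}\cup\{p_{\beta,a,i},s_{\beta,a,i}\}$ and an *opening set* $Q_{\beta,a,i}\cup\{p_{\beta,a,i+1},o_{\beta,a,i}\}$.
2. **Fillers.** Create $f=nr(m-1)$ new blocks of $d-1$ elements. Each block, together with any one loose element, forms a set.
3. **Images.** For each input set $E$ and each choice of $(a_y)_{y\in E}\in[r]^E$, include $\{s_{h(y),a_y,g_{a_y}(y)}:y\in E\}$, provided these slots are distinct.

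Remove duplicate sets, and put $k'=nrm+f+k$. The number of elements is
$$nrm\,d+nr(m-1)+n+f(d-1)=dk'=O_d(k\log^3k).$$
In particular, any packing of $k'$ sets covers every element exactly once.

**Soundness.** Take such a packing. Each block $Q_{\beta,a,i}$ is nonempty, so exactly one of its two wheel sets is used. If position $i$ uses its opening set, then position $i+1$ cannot use its closing set. Hence each wheel uses only opening sets or only closing sets; call it open or closed accordingly. The token forces exactly one open wheel in each bucket.

The packing contains $nrm$ wheel sets and $f$ fillers, and therefore exactly $k$ images. These images use only slots of open wheels. Among the slots $s_{h(y),a,g_a(y)}$ of an element $y$, exactly one lies in an open wheel. So two such images intersect whenever their input sets intersect. The $k$ images thus come from $k$ disjoint input sets.

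**Completeness.** Fix a packing of $k$ input sets. With probability at least $3/4$, its union is separated. In that case, open in each bucket one wheel whose map $g_a$ is injective on the packed elements of that bucket, and close the other wheels. The $k$ input sets have disjoint images in the open wheels.

By the element count, what remains uncovered is the $f$ filler blocks and exactly $f$ loose elements. Pairing them completes a packing of size $k'$. ∎
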